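\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newcommand\Z{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ray}{ray}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}[1]{\medskip\noindent\emph{#1}.}

\title{Homomorphisms of normal subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a normal subgroup of $\Out(F_n)$ that contains a nontrivial element of small support. We prove that every injective homomorphism from $N$ to $\Out(F_m)$ is induced by a finite cover of graphs, with no restriction on $m$. For $n\ge 8$ this applies to the Torelli subgroup and to all terms of its Johnson filtration, lower central series, and derived series. The main tools are twist trees and a recurrence property of free splittings.
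\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$ and let $\Gamma\leqslant\Out(F_n)$. We call $\rho:\Gamma\to\Out(F_m)$ a \emph{covering homomorphism} if $F_m$ can be identified with a subgroup of finite index in $F_n$ so that each $g\in\Gamma$ has a representative that preserves $F_m$ and restricts to a representative of $\rho(g)$. An element of $\Out(F_n)$ is \emph{supported in rank $r$} if some representative preserves a free factor of rank $r$ and fixes a complementary factor pointwise.

\begin{theorem}\label{main}
Let $r\ge2$ and $n\ge 2r+4$. Let $N$ be a normal subgroup of $\Out(F_n)$ containing a nontrivial element supported in rank $r$, and let $\Gamma\leqslant\Out(F_n)$ contain a subgroup of finite index in $N$. Then for every $m$, every injective homomorphism $\Gamma\to\Out(F_m)$ is a covering homomorphism.
\end{theorem}

The Torelli subgroup $\IA_n$ is the kernel of $\Out(F_n)\to\mathrm{GL}_n(\Z)$. The inner automorphisms of a rank 2 factor, extended by the identity, form a nonabelian free subgroup of $\IA_n$. So for $n\ge8$ the theorem applies to every term of the derived series, the lower central series, and the Johnson filtration of $\IA_n$. It also applies to the normal closure of any nontrivial power of a Nielsen automorphism, and to the kernel of the outer action on any free Burnside group. Some hypothesis on $N$ is needed, because $\Out(F_n)$ has free normal subgroups \cite{DGO}.

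Kordek and Margalit \cite{KM} showed for $n\ge7$ that every nontrivial homomorphism from the commutator subgroup $B_n'$ to the braid group $B_n$ extends to an automorphism, answering four questions of Lin. Here are counterparts of those questions for $N$, the last two allowing the target to vary.
\begin{itemize}
\item Is each injective endomorphism of $N$ onto?
\item Is it the restriction of an automorphism of $\Out(F_n)$?
\item Does each embedding of $N$ in $\Out(F_m)$ virtually extend to $\Out(F_n)$?
\item For which $m$ does $N$ virtually embed in $\Out(F_m)$, or in $\Aut(F_m)$?
\end{itemize}
The first three have positive answers. Virtual embeddings in $\Out(F_m)$ exist exactly when $m-1$ is a positive multiple of $n-1$, and there are none in $\Aut(F_m)$; see Corollary~\ref{cor}. We do not classify the non-injective homomorphisms, and we do not claim that the bound $2r+4$ is sharp.

\p{Prior results} For $m=n$, Farb--Handel \cite{FH} treated subgroups of finite index. Horbez--Wade \cite{HW} computed the abstract commensurators of $\IA_n$, of its Johnson filtration, and of the Burnside kernels. Closest to Theorem~\ref{main} is the theorem of Hensel--Horbez--Wade \cite{HHW} that for $n\geq4$ each embedding of $\IA_n$, or more generally of a twist-rich subgroup, in $\Out(F_n)$ is conjugate to the inclusion. Our hypothesis on supports is modeled on the one used by Brendle--Margalit \cite{BM} to compute automorphism groups of normal subgroups of mapping class groups.

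For $m>n$, covering homomorphisms were constructed by Bogopolski--Puga \cite{BP} and Bridson--Vogtmann \cite{BV}. In the other direction, Bridson--Vogtmann and then Kielak \cite{Kielak} excluded embeddings of the whole of $\Out(F_n)$ in small rank, reaching $n\ne m<\binom n2$ for $n\ge6$. Their proofs use torsion, which $\IA_n$ does not have. For braid groups, De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} recently classified the irreducible homomorphisms $B_n\to B_m$ for $n\ge5$ and all $m$.

\p{New tools: twist trees and recurrence} The automorphisms that multiply one basis element by a fixed word $a$ in a complementary factor form a totally symmetric set in the sense of \cite{KM}. This set has a further property, familiar from work of Formanek--Procesi \cite{FP} and Gersten \cite{Gersten}: the product of two of its elements is conjugate to each of them. Any conjugacy invariant that is additive on such products must therefore vanish. The conjugating element need not lie in $N$, however. Our recurrence lemma says that, after repeatedly factoring in this way, we return to an $N$-conjugate of the element we started with. This forces the images of our automorphisms to act as twists on a tree, from which we read off a map from a subgroup of $F_n$ to $F_m$.

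\p{Outline of the paper} Section~\ref{s:trees} develops twist trees, starting from the Kolchin theorem of Bestvina--Feighn--Handel. Section~\ref{s:walls} contains the recurrence lemma and uses it to attach finitely many maps to each free factor of moderate rank. In Section~\ref{s:proof} we assemble these maps and prove Theorem~\ref{main}. Section~\ref{s:cor} answers the four questions.

\section{Twist trees}\label{s:trees}

Let $E$ be a free group of finite rank $m\ge2$, identified with its group of inner automorphisms. Write $\gamma^\infty\in\partial E$ for the attracting point of $\gamma\neq1$. A homomorphism to $E$ is \emph{nonabelian} if its image is. Nonabelian subgroups of $E$ have trivial centralizer. Hence two homomorphisms to $E$ that agree, and are nonabelian, on a normal subgroup are equal. We use this without comment.

\begin{lemma}\label{generic}
Let $\alpha_1,\dots,\alpha_p:R\to E$ be distinct nonabelian homomorphisms. For any $q$ there are $k_1,\dots,k_q\in R$ such that the $pq$ elements $\alpha_i(k_a)$ are nontrivial and no two of them commute.
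\end{lemma}

\begin{proof}
Embed $E$ discretely in $\mathrm{PSL}_2(\mathbb C)$, and let $\mathbf G\leqslant\mathrm{PSL}_2(\mathbb C)^p$ be the Zariski closure of the image of $(\alpha_1,\dots,\alpha_p)$. It surjects onto each factor. By Goursat's lemma it is connected, and its projection to any two factors is either onto or the graph of a nontrivial inner automorphism. So each required condition defines a nonempty open subset of the irreducible variety $\mathbf G^q$.
\end{proof}

\p{Twistors} Fix a homomorphism $R\to\Out(E)$. A \emph{lift} is a homomorphism $R\to\Aut(E)$ covering it. Let $\theta:R\to E$ be nonabelian. At most one lift $\lambda$ fixes $\theta(R)$ pointwise. If there is one, we set
\[
\cH(\theta)=\{\xi\in\partial E:\ \lambda(a)^{-k}\xi\to\theta(a)^\infty \text{ as $k\to\infty$, for all $a$ with }\theta(a)\ne1\},
\]
and otherwise we set $\cH(\theta)=\emptyset$. If $\cH(\theta)\ne\emptyset$ we call $\theta$ a \emph{twistor} and $\cH(\theta)$ its \emph{half-space}. The group $E$ acts freely on the twistors by conjugation.

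A \emph{twist tree} for $R$ is a simplicial $E$-tree $T$ with trivial edge stabilizers, finitely many orbits of edges, and an invariant orientation of the edges, together with
\begin{itemize}
\item a lift $\lambda_v$ for each vertex $v$, with $\lambda_{\gamma v}=\gamma\lambda_v\gamma^{-1}$ for $\gamma\in E$, and
\item a homomorphism $\theta_e:R\to E_z$ for each edge $e$ from $o$ to $z$, with $\lambda_o(a)=\theta_e(a)\lambda_z(a)$.
\end{itemize}
Here $E_z$ is the stabilizer of $z$; it is fixed pointwise by $\lambda_z$. Each edge divides $\partial E$ into two clopen sets, which we require to be nonempty. The one on the side of $o$ is denoted $D_e$. The tree is \emph{reduced} if the $\theta_e$ are nonabelian and pairwise distinct. A twist tree for $R$ is also one for each subgroup of $R$.

\begin{lemma}\label{read}
Let $T$ be a twist tree for $R$. The twistors are exactly the nonabelian $\theta_e$, and $\cH(\theta)$ is the disjoint union of the $D_e$ with $\theta_e=\theta$. If $T$ is reduced, then each element of $E$ whose conjugacy class is fixed by $R$ fixes a vertex.
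\end{lemma}

\begin{proof}
Representatives of elements of $R$ act on $T$ by the rule that $\gamma\lambda_v(a)$ sends $v$ to $\gamma v$. The only representative of $a$ that fixes an edge $e$ from $o$ to $z$ is $\lambda_o(a)$. Thus $\lambda_z(a)^{-k}D_e=\theta_e(a)^kD_e$. Since $D_e$ is compact and misses $\partial E_z$, these sets converge to $\theta_e(a)^\infty$ when $\theta_e(a)\ne1$. So $D_e\subseteq\cH(\theta_e)$ if $\theta_e$ is nonabelian.

Assume that $T$ is reduced. Suppose that $\gamma$ is loxodromic and that its conjugacy class is fixed. Choose consecutive edges $e,e'$ of its axis meeting at the terminal vertex $z$ of $e$. Each $a\in R$ has a representative that commutes with $\gamma$, so some power $a^k$ has a representative fixing the axis pointwise. Therefore $\theta_e(a)=\theta_{e'}(a)$ for all $a$ if $e'$ ends at $z$, and $\theta_e(a)=1$ for all $a$ if $e'$ begins at $z$. Both are impossible. This proves the last statement.

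It follows that the image of a twistor $\theta$ fixes a vertex $z$, and that the corresponding lift is $\lambda_z$. Let $\xi\in\cH(\theta)$. Then $\xi\notin\partial E_z$, since $\lambda_z$ fixes $\partial E_z$ pointwise and $\theta$ is nonabelian. Nor can $\xi$ lie beyond an edge beginning at $z$, since the set of such points is closed, is invariant under $\lambda_z$, and misses $\partial E_z$. So $\xi\in D_e$ for an edge $e$ ending at $z$, and Lemma~\ref{generic} gives $\theta_e=\theta$.

For general $T$, restrict to $[R,R]$, where each $\theta_e$ is trivial or nonabelian. Collapse the edges with trivial $\theta_e$. Two remaining edges with $\theta_e=\theta_{e'}$ have the same terminal vertex, lie in different orbits, and have the same lift at their origins. We may thus fold them equivariantly, which replaces $D_e$ and $D_{e'}$ by their union. After finitely many folds the tree is reduced. A twistor for $R$ restricts to one for $[R,R]$, with a half-space at least as large, and is determined by this restriction. The lemma now follows from the reduced case and the first paragraph.
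\end{proof}

\p{Kolchin graphs} An outer automorphism is \emph{UPG} if it has polynomial growth and is unipotent on $H_1(E;\Z)$. Polynomially growing elements that act trivially on $H_1(E;\Z/3)$ are UPG. Let $P$ be finitely generated and let $P\to\Out(E)$ have UPG image. The Kolchin theorem \cite[Theorem 1.1]{BFH2} provides a marked graph $G$ with ordered oriented edges $e_1,e_2,\dots$ and representatives $f_g$ for $g\in P$ such that
\begin{itemize}
\item $f_g$ fixes the vertices, and $f_{gh}\simeq f_gf_h$ relative to the vertices;
\item $f_g(e_i)=e_iu_i(g)$, where $u_i(g)$ is a closed path in $e_1\cup\dots\cup e_{i-1}$.
\end{itemize}
(We have subdivided in order to remove prefixes.) Choose such a $G$ with the fewest edges. Then
\begin{equation}\label{val}
\text{each vertex is the origin of at least two edges, or of a loop fixed by every $f_g$.}
\end{equation}
Indeed, consider the lowest edge at a vertex $x$. If it ends at $x$ then it is fixed, and it can be collapsed unless it is a loop. If it is not a loop and is the only edge beginning at $x$, it can be collapsed toward its terminal vertex.

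Let $X$ be the universal cover of $G$. Representatives of elements of $P$ act on the vertices of $X$, and each vertex $x$ determines the lift $\lambda_x$ that fixes it. An \emph{$i$-block} is a component of the subgraph formed by all vertices and the preimages of $e_1,\dots,e_i$. Representatives permute the vertex sets of the $i$-blocks. Collapsing the $(i-1)$-blocks in an $i$-block $C$ gives a tree $T_C$, on which the representatives preserving $C$ act. Such a representative fixes an edge of $T_C$ exactly when it fixes the origin of that edge in $X$. We write $E_C$ for the stabilizer of $C$ in $E$.

Suppose that a group of representatives preserves $C$ and fixes no vertex of $C$. It then fixes no edge of $T_D$ for any block $D\subseteq C$. So it preserves a unique \emph{smallest block} $C'\subseteq C$, and acts on $T_{C'}$ with no fixed vertex. Anything that commutes with the group and preserves $C$ also preserves $C'$.

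For an edge $e$ over $e_i$ with origin $o$, let $C(e)$ be the $(i-1)$-block containing its terminal vertex. It is preserved by $\lambda_o$. We may equivariantly \emph{slide} the terminal vertex of $e$ to any vertex of $C(e)$. This does not affect the lifts, the vertex sets of blocks, the trees $T_C$, or \eqref{val}. Given $R\leqslant P$, we can slide so that $G$ is \emph{tight for $R$}: for each $e$, either $\lambda_o(R)$ fixes the terminal vertex, in which case we call $e$ \emph{fixed}, or it fixes no vertex of $C(e)$.

\begin{lemma}\label{paths}
Let $G$ be tight for $R$, and let $\lambda$ be a lift of $R$ fixing vertices $x$ and $x'$. The path from $x$ to $x'$ is a concatenation of fixed edges and paths $e\,p\,\overline{\gamma e}$, where $e$ is not fixed, $p\subseteq C(e)$, and $\gamma\in E_{C(e)}$ is nontrivial and fixed by $\lambda$. The endpoints of all these pieces are fixed by $\lambda$.
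\end{lemma}

\begin{proof}
The highest edges of the path form a segment with fixed endpoints in some $T_C$, so $\lambda$ fixes their origins. If such an edge $e$ is not fixed, then $C(e)$ contains no fixed vertex. The path must then enter and leave $C(e)$ through two edges that end there. These differ by an element of $E_{C(e)}$, which is fixed because both origins are. Now apply induction to the remaining subpaths.
\end{proof}

\p{Rays} A pair $(\Phi,C)$ is \emph{free} if the representative $\Phi$ preserves the block $C$ and fixes no vertex of $C$ and no nontrivial element of $E_C$. An edge $e$ with origin $o$ is a \emph{ray} of $g\in P$ if $(\lambda_o(g),C(e))$ is free. Let $\ray(g)$ be the number of $E$-orbits of rays.

We record one observation. Suppose that $(\Phi,D)$ is free and that $D'$ is the block one level up containing $D$. An edge of $T_{D'}$ at $D$ fixed by $\Phi$ must end in $D$, and two such edges would differ by a fixed element of $E_D$. Hence
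\begin{equation}\label{climb}
\text{either $(\Phi,D')$ is free, or $\Phi$ fixes exactly one edge of $T_{D'}$ at $D$, and it is a ray.}
\end{equation}

\begin{lemma}\label{rays}
The number $\ray(g)$ depends only on the conjugacy class of the image of $g$ in $\Out(E)$. If $P=M_1\times M_2$ and $g_j\in[M_j,M_j]$, then $\ray(g_1g_2)\ge\ray(g_1)+\ray(g_2)$.
\end{lemma}

\begin{proof}
Make $G$ tight for $\langle g\rangle$. For a representative $\Phi$ of $g$, let $Y$ be its set of fixed vertices in $X$ and let $\kappa=Y/\Fix(\Phi)$, a set of vertices of $G$. Put
\[
w(\Phi)=\#\{\text{edges of $G$ with origin in }\kappa\}-\#\kappa .
\]
This is minus the coefficient of the class of $\Phi$ in the Reidemeister trace of $f_g$, that is, minus its fixed point index. So it does not depend on $G$ \cite{Jiang}.

Suppose that $Y\ne\emptyset$. For a non-fixed edge $e$ with origin in $Y$, the group $Z_e=\Fix(\Phi)\cap E_{C(e)}$ acts freely on the edges of the axis of $\Phi$ in the tree of its smallest block. So $Z_e$ is trivial if $e$ is a ray and infinite cyclic otherwise. Form a graph from $Y$ and the edges with origin in $Y$, letting each non-fixed $e$ end at a vertex representing $C(e)$. This graph is connected by Lemma~\ref{paths}. It is a tree, since reduced paths in it give reduced paths in $X$. From the action of $\Fix(\Phi)$ on this tree we see that the number of rays with origin in $\kappa$ is $w(\Phi)+1-\rk\Fix(\Phi)$. By \eqref{val} we have $w(\Phi)\ge0$, and there are no such rays when $w(\Phi)=0$. Thus
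\[
\ray(g)=\sum_{w(\Phi)>0}\big(w(\Phi)+1-\rk\Fix(\Phi)\big),
\]
summed over $E$-conjugacy classes of representatives. This proves the first statement.

For the second, by symmetry it suffices to show that a ray $e$ of $g_1$ is a ray of $g_1g_2$ and not of $g_2$. Let $\Psi=\lambda_o(g_1)$, and let $C'\subseteq C(e)$ be its smallest block. The group $\lambda_o(M_2)$ acts by translations on the axis of $\Psi$ in $T_{C'}$, so $\lambda_o(g_2)$ fixes this axis. Hence $e$ is not a ray of $g_2$, and $\Phi=\lambda_o(g_1g_2)$ translates the axis. An element $\gamma\in E_{C'}$ fixed by $\Phi$ translates the axis by the same amount as $\Psi(\gamma)$. So $\Psi(\gamma)=\gamma$, and then $\gamma=1$. Thus $(\Phi,C')$ is free. Now climb from $C'$ to $C(e)$ using \eqref{climb}. The second alternative never occurs, for $\Psi$ would fix the unique edge and hence a vertex of $C(e)$.
\end{proof}

\p{Existence of twist trees} For a group $M$, let $M^\flat$ be the subgroup generated by all $[x^2,y^2]$.

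\begin{proposition}\label{exist}
Let $M_1$ and $M_2$ be countable groups, and let $M_1\times M_2\to\Out(E)$ have UPG image. Suppose that $\ray(g)=0$ for all $g\in M_1\cup M_2$. Then $R=M_1^\flat\times M_2^\flat$ has a reduced twist tree in which each $\theta_e$ factors through one of the two factors.
\end{proposition}

\begin{proof}
First let $P=M_1\times M_2$ be finitely generated. Consider an edge $e$ with origin $o$ such that $\lambda_o(R)$ fixes no vertex of $C(e)$, and let $C'\subseteq C(e)$ be the smallest block of $\lambda_o(P)$. Commuting groups that each fix a vertex of a tree have a common fixed vertex. So one factor, say $M_1$, contains an element that is loxodromic on $T_{C'}$.

Let $g\in M_1$ be any such element. The pair $(\lambda_o(g),C')$ is not free, since otherwise \eqref{climb} would lead to a ray. So the axis of $\lambda_o(g)$ is the axis of an element of $E_{C'}$, and some power $g^k$ has a representative fixing it pointwise. If $z$ and $z'=\delta z$ are origins of edges of the axis, then $\lambda_z(g)^k$ fixes $\delta$. Now $\lambda_z(g)$ acts unipotently on the free nilpotent quotients of $E$, so its periodic elements are fixed. Therefore
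\begin{equation}\label{axis}
\lambda_z(g)=\lambda_{z'}(g).
\end{equation}

Axes of elements of $E_{C'}$ that share an end coincide. So $\lambda_o(M_1)$ either preserves a line or acts irreducibly. In the first case $\lambda_o(R)$ would fix the line pointwise, contrary to assumption. So the action is irreducible, and $\lambda_o(M_2)$ fixes its minimal subtree $T_0$ pointwise.

Any two edges of $T_0$ lie on a common axis, and the loxodromics whose axes contain both generate $M_1$. Indeed, given $h\in M_1$, choose two such elements $g,g'$, translating in the same direction, so that $h$ does not carry the attracting end of $g'$ to the repelling end of $g$. Then $g^khg'^k$ is another such element for large $k$. By \eqref{axis}, the lift $\lambda_z$ of $P$ is therefore the same for all origins $z$ of edges of $T_0$, and it fixes $T_0$ pointwise. Slide the end of $e$ to one such $z$. The element $\theta_e(g)=\lambda_o(g)\lambda_z(g)^{-1}\in E$ acts on $T_0$ as $\lambda_o(g)$ does. So $\theta_e$ is a homomorphism that factors through $M_1$ and is nonabelian on $M_1^\flat$. Its image preserves $T_0$ and is hence fixed by $\lambda_z$. Also, an element of $E_{C(e)}$ fixed by $\lambda_o(R)$ preserves $C'$ and commutes with an irreducible action, so it is trivial.

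Slide all other edges so that they are fixed by $R$. By Lemma~\ref{paths}, vertices with the same lift of $R$ are now joined by fixed edges. Let $T$ be obtained from $X$ by collapsing the fixed edges. Then $\theta_e(R)$ fixes the terminal vertex of $e$ in $T$, and distinct vertices of $T$ have distinct lifts. By \eqref{val}, both sides of each edge meet $\partial E$. So $T$ is a reduced twist tree.

In general, exhaust the $M_j$ by finitely generated subgroups. We obtain reduced twist trees $T_i$ for increasing subgroups $R_i$ with union $R$. Terminal vertices have nontrivial stabilizers and there are no leaves, so the number of orbits of edges is bounded in terms of $m$. By Lemma~\ref{read}, each twistor of $R_i$ is the restriction of one of $R_{i+1}$. So the number of orbits is nondecreasing. Once it is constant, $T_{i+1}$ is a reduced twist tree for $R_i$ with the same twistors and half-spaces as $T_i$.

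These data determine a reduced twist tree. The partitions of $\partial E$ determine the underlying tree, a partition that occurs twice corresponding to two edges leaving a vertex of valence two. The lift at the terminal vertex of $e$ is the one fixing the image of $\theta_e$. So for large $i$ the $T_i$ are compatibly identified, and they give a twist tree for $R$.
\end{proof}

\section{Walls and recurrence}\label{s:walls}

From now on $F=F_n$ and $E=F_m$, and $N$, $r$, and $\rho:\Gamma\to\Out(E)$ are as in Theorem~\ref{main}. Since $\Gamma$ is infinite, $m\geq 2$. Fix $\Gamma_0\leqslant\Gamma$, normal of finite index in $N$, whose image acts trivially on $H_1(E;\Z/3)$. Free factors are actual subgroups, not conjugacy classes, and a \emph{letter} is a basis element or its inverse.

Any two bases of a free group are related by Nielsen moves, each of which changes one basis element. If the bases share some elements, the moves can be chosen to leave those alone \cite{Wade}. As in \cite{Putman}, we use this to propagate statements. It suffices to propagate among the objects defined by one basis, provided that bases differing by a move define a common object.

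\p{Walls} A \emph{wall} is a pair $s=(B,tB)$ with $F=B*\langle t\rangle$. We regard it as the oriented edge from $B$ to $tB$ in the Bass--Serre tree of this splitting. An oriented edge in the universal cover of a marked graph, lying over a nonseparating edge, defines a wall by collapsing the other orbits. In particular each letter $t$ of a basis has a wall $s_t$. The reverse of $s$ is denoted $\bar s$.

For $a\in B$, the \emph{twist} $\tau_s(a)$ fixes $B$ and sends $t$ to $a^{-1}t$. The map $\tau_s:B\to\Aut(F)$ is a homomorphism, injective modulo inner automorphisms. We say that $s$ is \emph{adjacent} to a free factor $A$ if $A\leqslant B$. The automorphisms fixing $A$ pointwise act transitively on these walls.

\p{Deep subgroups} For a proper free factor $A$, let $A_{(0)}$ be the group of $a\in A$ such that $\tau_s(a)$ represents an element of $N$, where $s$ is any adjacent wall. As $N$ is normal, $A_{(0)}$ is independent of $s$ and characteristic in $A$. It is nontrivial if $\rk A\ge r$. Indeed, $N$ then contains a nontrivial automorphism $\phi$ of $A$, extended by the identity, and so it contains $[\phi,\tau_s(a)]=\tau_s(\phi(a)a^{-1})$ for $s$ the wall of a letter fixed by $\phi$ outside $A$. Define
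\[
A_{(j+1)}=\big\langle\,[x^{j!},y^{j!}]:x,y\in A_{(j)}\big\rangle .
\]
We call the $A_{(j)}$ the \emph{deep subgroups} of $A$. They are characteristic, they are nontrivial when $\rk A\ge r$, and they increase with $A$. Each subgroup of finite index in $A_{(0)}$ contains one. A homomorphism to $E$ that is nonabelian on $A_{(j)}$ is nonabelian on $A_{(j+1)}$, and one that is abelian on $A_{(j)}$ is trivial on $A_{(j+1)}$. We identify homomorphisms that agree on some deep subgroup.

\p{The recurrence lemma} Fix a free factor $A$ with $r\le\rk A\le n-r$. Let $F=A*C$, and let $t$ and $u\ne t^{\pm1}$ be letters of a basis of $C$. Replace $u$ by $tu$, and let $s_1$ and $s_2$ be the walls of $t$ and $tu$ in the new basis. We say that $s=s_t$ \emph{splits} into the \emph{children} $s_1$ and $s_2$. The groups $\tau_{s_1}(A)$ and $\tau_{s_2}(A)$ commute, and
\[
\tau_s(a)=\tau_{s_1}(a)\,\tau_{s_2}(a)\qquad(a\in A).
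\]
The automorphisms fixing $A$ pointwise act transitively on the pairs (wall, child).

\begin{lemma}\label{recur}
Let $\mu$ be a real function on the walls adjacent to $A$, invariant under the automorphisms that fix $A$ pointwise and represent elements of $N$. If $\mu(s)\ge\mu(s')$ for every wall $s$ and child $s'$, then equality always holds.
\end{lemma}

\begin{proof}
Write $s\succ s'$ if $s'$ is reached from $s$ by passing to a child one or more times. For $w\in C$, let $c_w$ be the automorphism that fixes $A$ and conjugates $C$ by $w$. We claim that
\[
s_x\succ c_x(s_y)\quad\text{for all letters $x$ and $y\ne x^{-1}$ of $C$.}
\]
If $y\ne x$, then $c_x(s_y)$ is the wall of $xy$ in the basis where $y$ is replaced by $xy$, and this is a child of $s_x$. If $y=x$, then for each other basis element $z$ of $C$ we replace $z$ by $xz$, and then $(xz)^{-1}$ by $x(xz)^{-1}$. Each replacement changes the wall of $x$ into a child, and we end at $c_x(s_x)$.

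Since $\rk C\ge r$, there is a nontrivial cyclically reduced word $w=x_1\cdots x_l$ in $C_{(0)}$. Up to an inner automorphism, $c_w$ is the product of the twists by $w$ in the walls of all letters of $A$. So it represents an element of $N$. The claim gives
\[
s_{x_1}\succ c_{x_1}(s_{x_2})\succ c_{x_1x_2}(s_{x_3})\succ\dots\succ c_w(s_{x_1}).
\]
By transitivity and the normality of $N$, each pair (wall, child) is the first step of a chain whose two ends have the same value of $\mu$. As $\mu$ does not increase along the chain, it is constant there.
\end{proof}

\p{Twistors of a free factor} For $s$ adjacent to $A$, the deep subgroups of $A$ eventually map to $\Out(E)$ by $\rho\tau_s$. We write $\cH_s(\theta)$ for the corresponding half-spaces.

\begin{proposition}\label{factor}
Consider free factors with ranks between $r$ and $n-r$.
\begin{enumerate}
\item If $\tau_s(A)$ and $\tau_{s'}(A')$ commute in $\Out(F)$, then a product of sufficiently deep subgroups of $A$ and $A'$ has a reduced twist tree in which each $\theta_e$ factors through one factor.
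\item The set $W(A)$ of twistors of $\rho\tau_s$ on deep subgroups of $A$ is independent of the adjacent wall $s$, and $W(A)/E$ is finite.
\item If $s$ splits into $s_1$ and $s_2$, then $\cH_s(\theta)=\cH_{s_1}(\theta)\sqcup\cH_{s_2}(\theta)$ for all $\theta\in W(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $g\in N$ define $\rho^g$ on $\Gamma_0$ by $\rho^g(x)=\rho(gxg^{-1})$. Up to conjugacy it depends only on $g\Gamma_0$. If we sum a conjugacy invariant of $\rho^g\tau_s$ over $N/\Gamma_0$, we obtain a function of $s$ with the invariance required in Lemma~\ref{recur}. We do this three times.

We use the following facts from \cite[Section 3]{BFH1}. Each $\phi\in\Out(E)$ has a set $\cL(\phi)$ of attracting laminations, of size bounded in terms of $m$. This set is natural, is unchanged by passing to positive powers, and is empty exactly when $\phi$ has polynomial growth. For each such lamination $\Lambda$ there is a homomorphism from its stabilizer to $\mathbb R$ that is positive on $\psi$ exactly when $\Lambda\in\cL(\psi)$. In particular, a product of commuting polynomially growing elements has polynomial growth.

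Let $j$ be large and let $a\in A_{(j+1)}$. Let $s$ split into $s_1$ and $s_2$, and put $\phi_i=\rho^g\tau_{s_i}(a)$. The group $\rho^g\tau_{s_2}(A_{(j)})$ permutes $\cL(\phi_1)$, and its $j!$-th powers fix each $\Lambda\in\cL(\phi_1)$. So $\phi_2$ lies in the kernel of the homomorphism attached to $\Lambda$. Hence $\Lambda\in\cL(\phi_1\phi_2)\setminus\cL(\phi_2)$. By symmetry, the function $\mu(s)=\sum_g\#\cL(\rho^g\tau_s(a))$ satisfies
\[
\mu(s)\ge\mu(s_1)+\mu(s_2).
\]
Lemma~\ref{recur} gives $\mu=0$. So $\rho^g\tau_s(A_{(j+1)})$ is UPG, and so is the product of two such groups that commute.

Next let $a\in A_{(j+2)}$ and $\mu(s)=\sum_g\ray(\rho^g\tau_s(a))$. Apply Lemma~\ref{rays} to a finitely generated subgroup of $A_{(j+1)}$ whose commutator subgroup contains $a$. We obtain the same inequality, so again $\mu=0$. Proposition~\ref{exist} now gives (1), for each $\rho^g$.

Let $W^g(s)$ be the set of twistors of $\rho^g\tau_s$. By Lemma~\ref{read} it has finitely many $E$-orbits, and neither it nor its half-spaces depend on the depth, once that is large. Apply Lemma~\ref{read} to the tree for $s_1$ and $s_2$, restricted to each factor and to the diagonal. This gives $W^g(s)=W^g(s_1)\cup W^g(s_2)$, as well as the formula in (3). Lemma~\ref{recur}, applied to $\sum_g\#(W^g(s)/E)$, then gives $W^g(s_1)=W^g(s_2)$. So the walls of all letters of a basis of a complement to $A$ have the same twistors. A Nielsen move on a letter $t$ outside $A$ preserves the wall of $t$ or of $t^{-1}$, or exchanges them. This proves (2).
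\end{proof}

Suppose that $\psi\in\Aut(F)$ represents an element of $\Gamma_0$ and that $\Psi\in\Aut(E)$ represents its image. Directly from the definitions,
\begin{equation}\label{natural}
W(\psi A)=\Psi\, W(A)\,\psi^{-1}\quad\text{and}\quad \cH_{\psi s}(\Psi\theta\psi^{-1})=\Psi\,\cH_s(\theta).
\end{equation}
Taking $\psi$ inner, we see that $A$ acts on $W(A)$ on the right by $\theta\cdot a=\theta\circ\ad_a$. This action commutes with that of $E$, which is free and has finitely many orbits. So the formula $\theta\circ\ad_a=\ad_{\theta(a)}\circ\,\theta$ extends $\theta$ to a homomorphism on a subgroup of finite index in $A$. We always use this extension.

\section{Proof of Theorem~\ref{main}}\label{s:proof}

Before assembling the twistors we need one more tool, a rigidity property of equivariant maps.

\p{Virtual homomorphisms} Let $A$ be a free factor of $F$, possibly $F$ itself. A \emph{virtual homomorphism} on $A$ is a homomorphism $\theta:H\to E$ defined on a subgroup of finite index, up to restriction to smaller such subgroups. We take $H$ characteristic and write $\theta_v(k)=\theta(vkv^{-1})$ for $v\in A$. We say that $\theta$ is \emph{alive} if it is nonabelian on every free factor of rank 2 in $A$.

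Extend automorphisms of $A$ by the identity on a fixed complement, and consider the group of those that represent elements of $N$. We say that $\theta$ is \emph{equivariant} if for each $\psi$ in some subgroup of finite index there is a representative $\Psi$ of $\rho(\psi)$ with $\Psi\theta=\theta\psi$. Such a subgroup contains the twists in a given wall of $A$ by all sufficiently deep elements. Twistors are equivariant, by \eqref{natural} and the finiteness of $W(A)/E$.

The next lemma is a form of Baumslag's lemma on big powers \cite{Baumslag}. Let $A=B*\langle x_1,\dots,x_p\rangle$ and $M\leqslant H\cap B$. Each $\theta_v$ is trivial or nonabelian on $[M,M]$. We say that $k_1,\dots,k_p\in[M,M]$ are \emph{generic} if they satisfy Lemma~\ref{generic} for the distinct nontrivial restrictions of the finitely many $\theta_v$ under discussion. Let $\psi_\ell$ fix $B$ and send each $x_i$ to $k_i^\ell x_i$.

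\begin{lemma}\label{insert}
Let $w\in H$ be a nontrivial reduced word in the $x_i$, and let the $k_i$ be generic.
\begin{enumerate}
\item If $w$ is positive and begins with $x_i$, and $\theta$ is nonabelian on $M$, then $\theta\psi_\ell(w)\to\theta(k_i)^\infty$ as $\ell\to\infty$.
\item If every $\theta_v$ is nonabelian on $M$, then $\theta\psi_\ell(w)\ne1$ for large $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta\psi_\ell(w)=\prod\theta_v(k_i)^{\pm\ell}\cdot\theta(w)$, with one factor for each letter $x_i^{\pm1}$ of $w$, and with $v$ a prefix of $w$. Delete the trivial factors. In both cases, consecutive factors that commute are equal and have the same sign. After merging these, we have a product of high powers in which no two consecutive terms commute. It converges to the attracting point of its first term.
\end{proof}

In particular, under the hypothesis on $\theta$ in (1), and for $x_1^e,x_2^e\in H$, the words $x_1^ex_2^e$ and $x_2^ex_1^e$ have different limits. So $\theta\psi_\ell$ is nonabelian on $\langle x_1,x_2\rangle$ for large $\ell$.

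\begin{lemma}\label{deep}
Let $A$ be a proper free factor of rank at least $r+2$. A virtual homomorphism on $A$ that is nonabelian on some factor of rank $2$ is nonabelian on the deep subgroups of $A$.
\end{lemma}

\begin{proof}
For a factor $B$ of rank 2, let $S(B)$ be the set of $v\in A/H$ such that $\theta_v$ is nonabelian on $B$. It is invariant under right multiplication by $B$. Choose $B$ with $S(B)$ as large as possible, and a complementary basis $x_1,\dots,x_p$. Put $M=H\cap B$.

If $S(B)\ne A/H$, we may assume that $x_1$ does not preserve $S(B)$. Let $B'=\psi_\ell\langle x_1,x_2\rangle$ with $\ell$ large. The remark above, applied to each $\theta_v$ with $v\in S(B)$, gives $S(B')\supseteq S(B)$. But $S(B')$ is invariant under $\psi_\ell(x_1)$, which equals $x_1$ modulo $H$. This contradicts maximality.

So every $\theta_v$ is nonabelian on $B$. As $p\ge r$, each $A_{(j)}\cap H$ contains a nontrivial word $w$ in the $x_i$. It also contains $\psi_\ell(w)$, whose image is nontrivial by Lemma~\ref{insert}(2). A nontrivial normal subgroup of $\theta(H)$ is nonabelian.
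\end{proof}

\begin{lemma}\label{alive}
Let $\rk A\ge r+4$, and let $\theta$ and $\theta'$ be equivariant virtual homomorphisms on $A$.
\begin{enumerate}
\item If $\theta$ is nonabelian on a factor of rank $2$, or on the deep subgroups of a factor of corank $2$, then it is alive.
\item If $\theta$ and $\theta'$ are alive and agree on a factor of rank $3$, then $\theta=\theta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $A=B*\langle x_1,x_2\rangle$ and that $\theta$ is nonabelian on the deep subgroups of $B$. Take $M$ so deep that equivariance applies to $\psi_\ell$. Since $\theta\psi_\ell$ is nonabelian on $\langle x_1,x_2\rangle$, so is $\theta$. Combining this with Lemma~\ref{deep}, we see that being nonabelian passes from the factor spanned by two elements of a basis to the factor spanned by any two others. As $\rk A\ge5$, it propagates to all pairs in that basis, and then by Nielsen moves to all bases.

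(2) Let the given factor be $\langle x,y,z\rangle$, and write $A=B*\langle x\rangle$ with $y,z\in B$. Take $M$ deep in $B$ and $k$ generic for both $\theta$ and $\theta'$; both are nonabelian on $M$ by Lemma~\ref{deep}. The representatives of $\rho(\psi_\ell)$ attached to $\theta$ and to $\theta'$ both fix $\theta(H\cap\langle y,z\rangle)$, so they are equal. Hence $\theta\psi_\ell(x^e)=\theta'\psi_\ell(x^e)$ for all $\ell$, where $x^e\in H$. By Lemma~\ref{insert}(1), the elements $\theta(k)$ and $\theta'(k)$ commute. By genericity $\theta=\theta'$ on $[M,M]$, and hence on $B$.

Repeating this, and using Nielsen moves, we obtain agreement on every factor of corank 1. The intersections of these factors with $H$ generate a normal subgroup on which $\theta$ is nonabelian. So $\theta=\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $q=r+2$, so that $q+2\le n-r$. For a free factor $A$ of rank $q$, $q+1$, or $q+2$, let $\Omega(A)\subseteq W(A)$ be the set of twistors that are alive. It is invariant under $E$ and $A$. We proceed in five steps.
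\begin{itemize}
\item[] \emph{Step 1.} The sets $\Omega(A)$ are nonempty, and restriction identifies them.
\item[] \emph{Step 2.} They come from equivariant virtual homomorphisms $\Theta$ on $F$.
\item[] \emph{Step 3.} The half-spaces of $\Theta$ at a vertex of a Cayley tree partition $\partial E$.
\item[] \emph{Step 4.} The map $\Theta$ is injective and its image has finite index.
\item[] \emph{Step 5.} The homomorphism $\rho$ is a covering homomorphism.
\end{itemize}
Injectivity of $\rho$ is used only in Step 1.

\p{Step 1} We show that for $A\leqslant A'$ restriction is a bijection $\Omega(A')\to\Omega(A)$, and that it preserves $\cH_s$ for each $s$ adjacent to $A'$. We may assume that $\rk A'=q+2$.

Restrict a twist tree for $A'$ to a deep subgroup of $A$. By Lemma~\ref{read}, the elements of $W(A)$ are the restrictions of elements of $W(A')$ that are nonabelian on deep subgroups. The half-space of each is the union of the half-spaces of its extensions. An element of $\Omega(A')$ restricts to an element of $\Omega(A)$ by Lemma~\ref{deep}. Any extension of an element of $\Omega(A)$ is alive by Lemma~\ref{alive}(1), and so is unique by Lemma~\ref{alive}(2). This gives the bijection.

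Now let $\rk A=q$. The deep subgroups of $A$ act nontrivially because $\rho$ is injective, so their twist tree has an edge. An extension to $A'$ of the corresponding twistor is alive by Lemma~\ref{alive}(1). So the sets are nonempty.

\p{Step 2} Choose an ordered basis $x_1,\dots,x_n$ of $F$, and let $A=\langle x_1,\dots,x_q\rangle$. Let $x_i$ act on $\Omega(A)$ through the identification with $\Omega(\langle A,x_i\rangle)$. This defines a right action of $F$ that commutes with $E$. On each $\langle A,x_i,x_j\rangle$ it agrees with the natural action on $\Omega(\langle A,x_i,x_j\rangle)$. For $\theta\in\Omega(A)$, the equation
\[
\theta\cdot h=\ad_{\Theta(h)}\circ\,\theta
\]
defines a homomorphism $\Theta$ on the stabilizer of the $E$-orbit of $\theta$. This is a virtual homomorphism on $F$ extending $\theta$. Let $\Omega(F)$ be the set of all such $\Theta$.

We claim that $\Omega(F)$ does not depend on the ordered basis. The action is unchanged if we invert $x_n$, replace $x_n$ by $x_nx_{n-1}$, or exchange $x_i$ and $x_{i+1}$ for $i\ne q$. If we exchange $x_q$ and $x_{q+1}$, we identify the old and new sets through $\Omega(\langle x_1,\dots,x_{q+1}\rangle)$. This identification respects the actions, since each $x_i$ acts on both sets through $\Omega(\langle x_1,\dots,x_{q+1},x_i\rangle)$. These moves connect all ordered bases, and the claim follows.

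So each $\Theta\in\Omega(F)$ restricts to an element of $\Omega(A)$ for every $A$ of rank $q$, $q+1$, or $q+2$. By \eqref{natural} and the finiteness of $\Omega(F)/E$, it is equivariant. Fix one such $\Theta:H\to E$.

\p{Step 3} For a wall $s=(B,tB)$, set $\cH_s=\cH_s(\Theta|_A)$, where $A$ is a factor of rank $q$ in $B$. This is a nonempty clopen set. By Step 1 it is the same for two choices of $A$ that lie in a factor of $B$ of rank $q+1$, and hence for all choices. By \eqref{natural},
\begin{equation}\label{equiv}
\cH_{hs}=\Theta(h)\,\cH_s\qquad(h\in H).
\end{equation}

We first show that $\cH_s\cup\cH_{\bar s}=\partial E$. The groups $\tau_s(A)$ and $\tau_{\bar s}(tAt^{-1})$ commute in $\Out(F)$. In the tree from Proposition~\ref{factor}(1), we have $\cH_s=D_e$ and $\cH_{\bar s}=D_{e'}$ for distinct edges $e$ and $e'$. Call their terminal vertices $z$ and $z'$. For $a\neq 1$ deep in $A$, let $\Psi$ be the representative of $\rho\tau_s(a)$ with $\Psi\Theta=\Theta\tau_s(a)$. It fixes $\Theta(H\cap A)$, so it is the one given by $\lambda_z$. It acts on $\Theta(H\cap tAt^{-1})$ as conjugation by $\Theta(a)^{-1}$.

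Let $\xi$ be a limit point of the image of $\theta_{e'}$, a nonabelian subgroup of $E_{z'}\cap\Theta(H\cap tAt^{-1})$. This subgroup is not fixed by $\lambda_z$, so $z'\ne z$ and $\xi\notin\partial E_z$. Thus $\Psi^{-k}\xi=\Theta(a)^k\xi\to\Theta(a)^\infty$ whenever $\Theta(a)\neq1$. That is, $\xi\in D_e$, and so $z'$ lies on the origin side of $e$. Symmetrically, $z$ lies on the origin side of $e'$. The path from $z$ to $z'$ therefore begins with $\bar e$ and ends with $e'$, and $D_e\cup D_{e'}=\partial E$.

Let $\chi(s)$ be the indicator function of $\cH_s$, and put $\zeta(s)=\chi(s)+\chi(\bar s)-1\ge0$. Consider a marked graph with a trivalent vertex whose removal leaves the graph connected. The three edges leaving a lift of this vertex define walls $s_1,s_2,s_3$; we call these a \emph{triad}. Every wall belongs to a triad. Collapse a maximal tree in the rest of the graph, and then the third edge. In the resulting rose, $s_1$ and $s_2$ are the walls of two letters, and they are the children of $\bar s_3$. Proposition~\ref{factor}(3) gives
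\begin{equation}\label{add}
\chi(\bar s_3)=\chi(s_1)+\chi(s_2).
\end{equation}
So $\zeta(s_3)=\chi(s_1)+\chi(s_2)+\chi(s_3)-1$, and by symmetry $\zeta(s_1)=\zeta(s_2)=\zeta(s_3)$. At a point where this common value were 1, the right side of \eqref{add} would be 2. Hence $\zeta=0$, and $\cH_{\bar s}$ is the complement of $\cH_s$.

Now fix a basis, and list its letters as $y_1,\dots,y_{2n}=x_1,\dots,x_n,x_1^{-1},\dots,x_n^{-1}$. For $1\le k\le2n-1$, blow up the vertex of the rose into an edge pointing toward the half-edges $y_1,\dots,y_k$, and let $S_k$ be the wall of this edge. Then $S_1=s_{y_1}$ and $\bar S_{2n-1}=s_{y_{2n}}$. For $k\le2n-2$ the walls $S_k$, $s_{y_{k+1}}$, $\bar S_{k+1}$ form a triad, because $x_1$ or $x_n$ has one half-edge among $y_1,\dots,y_k$ and the other among $y_{k+2},\dots,y_{2n}$. Summing \eqref{add} over these triads gives $\sum_k\chi(s_{y_k})=1$. The same holds for conjugates of the basis. So, identifying oriented edges of the Cayley tree with their walls, the sets $\cH_e$ for the edges $e$ leaving any vertex partition $\partial E$.

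\p{Step 4} By Step 3, each $\xi\in\partial E$ determines a unique reduced ray $e_1e_2\cdots$ from the identity with $\xi\in\cH_{e_k}$ for all $k$. The sets $\cH_{e_k}$ are nested along any reduced ray, so by compactness every ray occurs. We obtain a surjection $\partial E\to\partial F$, which is $H$-equivariant by \eqref{equiv}. Hence $\Theta$ is injective.

Given $\xi$, pass to a subsequence so that $e_k=h_ke$ for a fixed edge $e$ and distinct $h_k\in H$. We may also assume that $\Theta(h_k)\to\alpha$ and $\Theta(h_k)^{-1}\to\beta$ in $E\cup\partial E$. Then $\Theta(h_k)^{-1}\eta\to\beta$ for every $\eta\ne\alpha$ in $\partial E$. Choose such an $\eta$ outside $\cH_{e_1}$. We have $\Theta(h_k)^{-1}\eta\notin\cH_e$, and so $\beta\notin\cH_e$. But $\Theta(h_k)^{-1}\xi\in\cH_e$, so $\xi=\alpha$. Thus the finitely generated group $\Theta(H)$ has limit set $\partial E$, and it has finite index in $E$.

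\p{Step 5} We claim that if $\Theta'$ is another equivariant, injective virtual homomorphism on $F$ with image of finite index, then $\Theta'=\Theta\circ\ad_f$ for a unique $f\in F$.

Consider $c=\Theta^{-1}\Theta':H'\to F$. The two lifts to $\Aut(E)$ attached to $\Theta$ and $\Theta'$ agree modulo $E$. On a subgroup of finite index they therefore agree modulo a characteristic subgroup of finite index in $E$ contained in $\Theta(H)$. It follows that $c$ is equivariant for the inclusion $N\to\Out(F)$.

Let $s=(B,tB)$, and let $M$ be a sufficiently deep subgroup of $B$. The Bass--Serre tree of $s$ is a reduced twist tree for $\tau_s|_M$. The conjugacy class of each element of $c(H'\cap B)$ is fixed by $\tau_s(M)$. By Lemma~\ref{read}, we may compose $c$ with an inner automorphism so that $c(H'\cap B)\leqslant B$. The representative of $\tau_s(a)$ given by equivariance fixes this subgroup, so it is $\tau_s(a)$ itself. That is, $c\,\tau_s(a)=\tau_s(a)\,c$ for $a\in M$.

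Take $w\ne1$ in $H'\cap tBt^{-1}$. Then $\tau_s(a)(w)=a^{-1}wa$, and so
\[
\tau_s(a)(c(w))=c(a)^{-1}c(w)\,c(a).
\]
In particular $c(w)\notin B$. Let $b$ be the initial $B$-syllable of $c(w)$, possibly trivial. The right side has initial syllable $c(a)^{-1}b$. The left side has initial syllable $ba^{-1}$ or $b$, according to whether the next letter is $t$ or $t^{-1}$. The latter is impossible for $a\ne1$. So $c=\ad_b$ on $M$, and hence on $H'\cap B$. Lemma~\ref{alive}(2), applied to the inclusion of $N$, gives $c=\ad_b$. The claim follows.

For $\gamma\in E$, the claim gives $\ad_\gamma\Theta=\Theta\ad_{\iota(\gamma)}$ for a unique $\iota(\gamma)\in F$. The map $\iota:E\to F$ is an injective homomorphism, and $\iota\Theta$ is the identity of $H$. So $\iota(E)$ has finite index in $F$.

Finally, let $\psi$ represent any element of $\Gamma$, and let $\Psi$ represent its image. Since $N$ is normal, $\Psi\Theta\psi^{-1}$ is equivariant. By the claim we may change $\psi$ by an inner automorphism so that $\Psi\Theta=\Theta\psi$. Then $\iota\Psi=\psi\iota$. So $\psi$ preserves $\iota(E)$ and restricts to $\Psi$, as required.
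\end{proof}

\section{Endomorphisms and virtual embeddings}\label{s:cor}

We now return to the questions of the introduction.

\begin{corollary}\label{cor}
Let $N$ and $\Gamma$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item Each injective homomorphism $\Gamma\to\Out(F_n)$ is conjugation by an element of $\Out(F_n)$. In particular each injective endomorphism of $N$ is an automorphism.
\item Each injective homomorphism $\Gamma\to\Out(F_m)$ agrees, on a subgroup of finite index, with an embedding of a subgroup of finite index in $\Out(F_n)$.
\item A subgroup of finite index in $\Gamma$ embeds in $\Out(F_m)$ if and only if $m=d(n-1)+1$ for some $d\ge1$.
\item The group $\Gamma$ does not embed in $\Aut(F_m)$ for any $m$.
\end{enumerate}
\end{corollary}

\begin{proof}
A subgroup $E$ of index $d$ in $F$ has rank $d(n-1)+1$. With Theorem~\ref{main}, this gives (1) and the necessity in (3).

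For such an $E$, let $L\leqslant\Out(E)$ consist of the classes of restrictions of automorphisms of $F$ that preserve $E$. By uniqueness of roots, an automorphism of $F$ is determined by its restriction. So $L$ maps with finite kernel onto a subgroup of finite index in $\Out(F)$. The map is injective on a torsion-free subgroup of finite index in $L$. Its inverse there gives (2), and also the sufficiency in (3), which is due to Bridson--Vogtmann \cite{BV}.

For (4), embed $\Aut(F_m)$ in $\Out(F_m*\Z)$, where it fixes a nontrivial conjugacy class. If $\Gamma$ embedded in $\Aut(F_m)$, then by Theorem~\ref{main} it would fix the conjugacy class of some $\gamma\ne1$ in $F$. But $\gamma$ is loxodromic in the Bass--Serre tree of some wall $s$. By Lemma~\ref{read}, its conjugacy class is then moved by deep twists in $s$, and these lie in $\Gamma$.
\end{proof}

\end{document}
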